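\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{section}{part}
\numberwithin{equation}{part}
\newtheorem{thm}{Theorem}[part]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newenvironment{example*}{\begin{trivlist}\item{\bf Example.\,}}{\end{trivlist}}
\newenvironment{named}[1]{\begin{trivlist}\item{\bf #1\,}\it}{\end{trivlist}}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Fl}{\mathit{Fl}}
\newcommand{\GL}{\mathit{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\codim}{\operatorname{codim}}
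\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\def\<{\langle}
\def\>{\rangle}

\begin{document}

\title[Duality and saturation for quiver filtrations]
{Duality and saturation for quiver filtrations and quiver polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
We study filtrations of quiver representations whose subquotients have
prescribed dimension vectors. Suppose the quiver is acyclic and the
filtrations of a general representation have expected dimension zero. We
prove that their number is the dimension of a space of semi-invariants of
a parabolic group. One explicit determinant puts this space in duality
with a second such space, and every general representation supplies a
pair of dual bases.

For an arbitrary quiver, multiplying all the dimension vectors by $t$
multiplies the codimension of the locus of filtered representations by
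exactly~$t^2$. This codimension can be computed in deterministic
polynomial time. These results extend theorems of Schofield,
Derksen--Weyman, and Derksen--Schofield--Weyman from subrepresentations
to filtrations of any length.

It follows that the coefficients of the quiver polynomials of all Dynkin
quivers, in every orientation, share three properties of
Littlewood--Richardson numbers. They are dimensions of spaces of
semi-invariants, they satisfy a saturation theorem, and their vanishing
is decidable in polynomial time.
\end{abstract}

\maketitle
\tableofcontents

\part*{Introduction}

\subsection*{Overview}

The class of a degeneracy locus for a quiver of vector bundles is a
universal polynomial in Chern classes. For equioriented quivers of
type~$A$, Buch and Fulton expanded it in products of Schur functions
\cite{BF}, and Knutson, Miller, and Shimozono proved that the
coefficients count factor sequences \cite{KMS}. That proof passes through
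the Zelevinsky map to a Schubert variety. Its authors raised the problem
of describing quiver polynomials for the other quivers of finite type,
where they had no such map. Buch later defined the coefficients for every
acyclic quiver \cite{Buch}.

The model for these coefficients is the family of Littlewood--Richardson
numbers, and a counting rule is only part of what is known about that
family. Its members are dimensions of spaces of invariants. Whether they
vanish is unaffected by scaling \cite{KT}, and as a result it can be
decided efficiently. Quivers explain these facts. A
Littlewood--Richardson number counts subrepresentations of a general
quiver representation, and all such counts are dimensions of spaces of
semi-invariants \cite{DSW} and are saturated \cite{Schofield,DW}.

Quiver polynomials come instead from \emph{filtrations} with many steps
\cite{Reineke}, and the theory for one subrepresentation cannot simply be
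iterated. A subrepresentation and its quotient vary independently, under
a reductive group. The subobjects and quotients of a longer filtration
overlap, and the group that acts on them is parabolic. In this paper we
prove duality and saturation for filtrations of any length, derive a
polynomial time algorithm, and apply all three to quiver polynomials.

\subsection*{The four theorems}

We work over $\CC$. Let $Q$ be a finite quiver, with vertices $x$ and
arrows $a\colon ta\to ha$. Its Euler form is
\[
 \<\alpha,\alpha'\>=\sum_x\alpha(x)\alpha'(x)-\sum_a\alpha(ta)\alpha'(ha).
\]
A \textbf{type} is a list $\beta=(\beta_1,\dots,\beta_m)$ of dimension
vectors. Let $R$ be the space of representations of dimension
$\alpha=\sum\beta_i$. Let $X_\beta$ be the variety of pairs consisting of
a point of $R$ and a chain of subrepresentations whose successive
quotients have dimensions $\beta_1,\dots,\beta_m$. The image of the
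projection $\pi\colon X_\beta\to R$ is the \textbf{filtration locus}
$\Omega_\beta$. Set
\[
 \chi(\beta)=\dim X_\beta-\dim R=\sum_{i<j}\<\beta_i,\beta_j\>,
 \qquad h(\beta)=\dim X_\beta-\dim\Omega_\beta .
\]
When $\chi(\beta)=0$, a general representation has a finite number
$N(\beta)\geq0$ of filtrations of type~$\beta$.

\subsubsection*{Duality (parabolic semi-invariants)}

Let $R_\beta\subseteq R$ be the subspace of block upper triangular
representations, and let $P$ be the group of block upper triangular
changes of basis. For $A,B\in R_\beta$, the rule $f\mapsto fA-Bf$ induces
a linear map between spaces of matrices taken modulo block upper
triangular ones. If $\chi(\beta)=0$, then source and target have equal
dimension, and we write $\theta(A,B)$ for the determinant. It is a
$P$-semi-invariant in each argument. Let $S_\beta$ and $T_\beta$ be the
spaces of \emph{all} polynomials on $R_\beta$ that transform as $\theta$
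does in its first and second arguments, respectively.

\begin{named}{Theorem (Duality).}
If $Q$ is acyclic and $\chi(\beta)=0$, then
\[
 \dim S_\beta=\dim T_\beta=N(\beta).
\]
If $M_1,\dots,M_{N(\beta)}\in R_\beta$ are block triangular forms of one
general representation, one form for each of its filtrations, then
\[
 \theta(A,B)=\sum_{k=1}^{N(\beta)}
 \frac{\theta(A,M_k)\,\theta(M_k,B)}{\theta(M_k,M_k)},
\]
and the functions $\theta(\,\cdot\,,M_k)$ and $\theta(M_k,\,\cdot\,)$ are
bases of $S_\beta$ and~$T_\beta$.
\end{named}

This is Theorem~\ref{t:duality}. If some $\<\beta_i,\beta_j\>$ with $i<j$
is nonzero, then $\theta$ vanishes on every pair of block diagonal
representations. The semi-invariants are then not functions of the
subquotients alone, a situation that cannot arise for $m=2$.

\begin{example*}
Let $Q$ have two vertices and two parallel arrows, and take
$\beta_i=(1,1)$ for $i=1,\dots,m$. A general pencil of $m\times m$
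matrices has $m$ distinct eigenvalues, and a filtration is an ordering of
them. Hence $N(\beta)=m!$. If two triangular pencils have diagonal
entries $(a_i,b_i)$ and $(a'_i,b'_i)$, then
\[
 \theta=\pm\prod_{i<j}(a_ib'_j-b_ia'_j).
\]
The space $S_\beta$ consists of the forms of degree $m-i$ in $(a_i,b_i)$
for each~$i$, and it has dimension $m(m-1)\cdots1$.
\end{example*}

\subsubsection*{Saturation (codimensions of filtration loci)}

The next result has no hypothesis on $Q$ or on $\chi(\beta)$. Write
$t\beta=(t\beta_1,\dots,t\beta_m)$.

\begin{named}{Theorem (Saturation).}
For every quiver, every type $\beta$, and every integer $t\geq1$,
\[
 \codim\Omega_{t\beta}=t^2\codim\Omega_\beta .
\]
In particular, a general representation of dimension $t\alpha$ has a
filtration of type $t\beta$ if and only if a general representation of
dimension $\alpha$ has one of type~$\beta$.
\end{named}

This is contained in Theorem~\ref{t:kernel}.

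\begin{example*}
Let $Q$ be a single arrow, and let $\beta=((2,1),(1,2))$. We ask that a
$3\times3$ matrix carry some plane into a line. Here $\chi(\beta)=0$, but
$\Omega_\beta$ is the hypersurface of singular matrices, so $h(\beta)=1$
and $N(\beta)=0$. The locus $\Omega_{t\beta}$ consists of the
$3t\times3t$ matrices of corank at least~$t$, and it has
codimension~$t^2$.
\end{example*}

\subsubsection*{Algorithm (partially commuting variables)}

\begin{named}{Theorem (Algorithm).}
The codimension of\/ $\Omega_\beta$ can be computed deterministically in
time polynomial in the size of $Q$, in $m$, and in $\sum_x\alpha(x)$.
\end{named}

This is Theorem~\ref{t:algorithm}. Both the quiver and the number of
steps are part of the input.

\subsubsection*{Quiver coefficients (all Dynkin types)}

Let $M$ be a representation of a Dynkin quiver. Following \cite{Buch},
the equivariant class of its orbit closure has a unique expansion
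\[
 [\,\overline{\mathcal O}_M]=\sum_\mu c_\mu(M)\prod_x s_{\mu_x}(\VV_x-\MM_x),
 \qquad \MM_x=\bigoplus_{ha=x}\VV_{ta}.
\]
Here $\VV_x$ is the universal bundle at $x$, and $\mu_x$ is a partition
with at most $\dim M_x$ rows. For equioriented type~$A$ these are the
quiver constants of \cite{BF,KMS}, up to a convention on transposing
partitions. Let $t*\mu$ be obtained from $\mu$ by replacing every box
with a $t\times t$ square.

\begin{named}{Theorem (Quiver coefficients).}
Let $Q$ be a Dynkin quiver with any orientation, and suppose
$\sum_x|\mu_x|=\codim\overline{\mathcal O}_M$.
\begin{enumerate}
\item $c_\mu(M)=\dim S_\beta$ for an explicit type $\beta$ on a larger
acyclic quiver.
\item For each $t\geq1$, we have $c_{t*\mu}(M^{\oplus t})\neq0$ if and
only if $c_\mu(M)\neq0$.
\item Given the multiplicities of the indecomposable summands of $M$, one
can decide whether $c_\mu(M)=0$ deterministically, in time polynomial in
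$\dim M$ and the size of~$Q$.
\end{enumerate}
\end{named}

This is Corollary~\ref{c:dynkin}. Theorem~\ref{t:coeff} gives a version
for every filtration locus of every acyclic quiver. Nonnegativity, which
Buch conjectured, is the easy part. It is visible as soon as the
coefficient is written as a number of filtrations.

\begin{example*}
The running example in the Introduction of \cite{KMS} has dimension
vector $(1,3,3,1)$. Its four factor sequences have shapes
\[
 ((1),(1),\varnothing),\quad(\varnothing,(2),\varnothing),\quad
 (\varnothing,(1,1),\varnothing),\quad(\varnothing,(1),(1)).
\]
Multiply all the ranks by $t$. The inflations of these four lists occur
in the new quiver polynomial, and no other list of the form $t*\mu$ does.
For instance, no factor sequence has shape $((t^t),\varnothing,(t^t))$.
\end{example*}

\subsection*{Proofs via two filtrations of one representation}

The function $\theta(A,A)$ is the Jacobian of $\pi$. The proofs consist
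in comparing the diagonal $A=B$ with pairs that lie off it.

For saturation, we give a general filtered representation a second
filtration, chosen generally in the same fiber of $\pi$. The relative
position of the two filtrations determines $h(\beta)$ by a quadratic
formula. The same formula bounds the kernel of $f\mapsto fA-Bf$ from
below when $A$ and $B$ are unrelated, and the bound persists under
scaling. The generic rank is therefore only rescaled when the entries of
$A$ and of $B$ are replaced by matrices acting on two different tensor
factors. Ranks of that kind can be computed deterministically.

For duality, two different filtrations of one representation give a zero
of $\theta$. This shows $\dim S_\beta\geq N(\beta)$. To get the reverse
inequality, we sum over a fiber of $\pi$ to define a pairing of $S_\beta$
with $T_\beta$, and we show that it does not depend on the fiber. A
semi-invariant that vanishes on one general fiber then vanishes on all of
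them. When $N(\beta)=0$ the nonempty fibers have positive dimension, and
a residue computation on one of them shows that $S_\beta=0$.

\subsection*{Related notions and extensions}

For $m=2$, saturation goes back to Schofield's theory of general
representations \cite{Schofield} and to Derksen and Weyman \cite{DW}, and
duality is due to Derksen, Schofield, and Weyman \cite{DSW}. The idea
that the solutions of an enumerative problem give independent
determinants is Belkale's \cite{Belkale}. In \cite{Belkale,DSW} the
matching upper bound comes from Littlewood--Richardson calculus. Our
substitute for it uses traces and residues in the manner of Griffiths and
Harris \cite{Griffiths,GH}. The vanishing argument resembles the one by
which Pragacz, Srinivas, and Pati obtain acyclic line bundles from a
diagonal cut out by a section \cite{PSP}.

For longer filtrations, the closest work is that of Fei \cite{Fei}. He
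expresses characteristic numbers of flag varieties of general
representations as integer combinations, with signs, of dimensions of
semi-invariants of auxiliary quivers. Proposition~\ref{p:legs} below
writes each Schubert number of such a variety as a single dimension.
Schubert structure constants of type~$A$ are numbers $N(\beta)$ for
quivers with three arms. For these, Watanabe gave a dimension formula
using modules over the Borel subalgebra \cite{Watanabe}, Pak and
Robichaux gave a randomized vanishing test \cite{PR}, and a counting rule
has just appeared \cite{Three}.

Our results have three limitations. First, the positive formula is a
dimension with an explicit basis, so we do not obtain analogues of lacing
diagrams or factor sequences in types $D$ and~$E$. Second, the algorithms
are polynomial in the dimensions, not in their logarithms. Third, we say
nothing about $K$-theory or positive characteristic.

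\subsection*{Organization}

Part~\ref{part:loci} fixes notation. Parts~\ref{part:sat}
and~\ref{part:dual}, which are independent of each other, prove
saturation and duality. Part~\ref{part:coeff} turns quiver coefficients
into numbers of filtrations. Apart from standard facts, the only outside
result we use is Theorem~\ref{t:ACM}, and it is needed only for the
algorithms.

\part{Geometry of filtration loci}\label{part:loci}

\section{Flags and filtrations}

A \textbf{graded space} is a family $V=(V_x)$ of finite-dimensional
vector spaces indexed by the vertices of~$Q$. For two graded spaces, put
\[
 \g(V,W)=\bigoplus_x\Hom(V_x,W_x),\qquad
 R(V,W)=\bigoplus_a\Hom(V_{ta},W_{ha}).
\]
A \textbf{flag of type} $\beta$ in $V$ is a chain
$0=F_0\subseteq F_1\subseteq\dots\subseteq F_m=V$ of graded subspaces with
$\dim F_i/F_{i-1}=\beta_i$. These flags form a smooth projective variety
$\Fl_\beta$, homogeneous under $G=\prod_x\GL(V_x)$. If $F$ and $E$ are
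flags with $m$ steps in $V$ and $W$, let
$\g(F,E)\subseteq\g(V,W)$ and $R(F,E)\subseteq R(V,W)$ consist of the
maps that carry $F_i$ into $E_i$ for all~$i$. Denote the quotients by
\[
 C^0(F,E)=\g(V,W)/\g(F,E),\qquad C^1(F,E)=R(V,W)/R(F,E).
\]

The group $G$ acts on $R=R(V,V)$ by
$(g\cdot M)_a=g_{ha}M_ag_{ta}^{-1}$. The variety
\[
 X_\beta=\{(M,F)\in R\times\Fl_\beta: M\in R(F,F)\}
\]
is a vector bundle over $\Fl_\beta$, so it is smooth and irreducible. The
projection $\pi\colon X_\beta\to R$ is proper. With the notation of the
Introduction,
\begin{equation}\label{eq:codim}
 \codim\Omega_\beta=h(\beta)-\chi(\beta).
\end{equation}

Let $\EE_\beta$ be the vector bundle on $\Fl_\beta$ with fiber
$C^1(F,F)$. Each $M\in R$ defines a section of it, whose zero scheme is
$\pi^{-1}(M)$. These sections generate $\EE_\beta$, so a general one is
transverse to the zero section. If $\chi(\beta)=0$, we obtain
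\begin{equation}\label{eq:N}
 N(\beta)=\int_{\Fl_\beta}\ctop(\EE_\beta),
\end{equation}
and $N(\beta)>0$ if and only if $h(\beta)=0$.

\section{The comparison map}

\begin{defn}
Let $\xi=(A,F)$ and $\eta=(B,E)$ be representations with filtrations of
$m$ steps. Their \textbf{comparison map} is
\[
 d_{\xi,\eta}\colon C^0(F,E)\longrightarrow C^1(F,E),\qquad
 f\longmapsto fA-Bf=(f_{ha}A_a-B_af_{ta})_a .
\]
\end{defn}

It is well defined because $A$ preserves $F$ and $B$ preserves~$E$.

\begin{lemma}\label{l:tangent}
The derivative of $\pi$ at $\xi=(M,F)$ has the same kernel and cokernel
as $d_{\xi,\xi}$. Consequently
$h(\beta)=\min_{\xi\in X_\beta}\dim\ker d_{\xi,\xi}$.
\end{lemma}

\begin{proof}
The tangent space $T_\xi X_\beta$ contains $R(F,F)$, with quotient
$T_F\Fl_\beta=C^0(F,F)$. The derivative of $\pi$ is the identity on
$R(F,F)$. It sends the tangent vector induced by $f\in\g(V,V)$ to
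$fM-Mf$. The induced map $C^0(F,F)\to R/R(F,F)$ is therefore
$d_{\xi,\xi}$. The last claim follows from generic smoothness.
\end{proof}

\part{Saturation}\label{part:sat}

\section{A second filtration}

Any two flags $F,F'$ of type $\beta$ in $V$ have a common splitting
\[
 V=\bigoplus_{i,j}V_{ij},\qquad
 F_k=\bigoplus_{i\leq k}V_{ij},\qquad F'_l=\bigoplus_{j\leq l}V_{ij}.
\]
The array $\delta=(\delta_{ij})$ of dimension vectors of the $V_{ij}$ is
the \textbf{position} of $(F,F')$. There are finitely many positions, and
they index the $G$-orbits on $\Fl_\beta\times\Fl_\beta$. Put
\[
 e(\delta)=\sum_{i<k,\ j\geq l}\<\delta_{ij},\delta_{kl}\>.
\]

\begin{lemma}\label{l:count}
Let $(F,F')$ have position $s\delta$ in $V$, and let $(E,E')$ have
position $t\delta$ in~$W$. Let $U^0\subseteq C^0(F,E)$ and
$U^1\subseteq C^1(F,E)$ be the images of $\g(F',E')$ and $R(F',E')$. Then
\[
 \dim U^0-\dim U^1=st\,e(\delta).
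\]
\end{lemma}

\begin{proof}
Choose common splittings of $V$ and of $W$. The block of maps from
$V_{ij}$ to $W_{kl}$ respects the primed flags when $l\leq j$, and it
respects the unprimed flags when $k\leq i$. Thus $U^0$ and $U^1$ are the
sums of the blocks with $i<k$ and $j\geq l$. Each such block contributes
$\<s\delta_{ij},t\delta_{kl}\>$ to the difference.
\end{proof}

Let $Y_\delta$ be the variety of triples $(M,F,F')$ in which $(F,F')$ has
position $\delta$ and $M$ preserves both flags. It is a vector bundle
over a $G$-orbit, so it is irreducible. Call $\delta$ \textbf{generic} if
the map $Y_\delta\to X_\beta$ that forgets $F'$ is dominant.

\begin{prop}\label{p:second}
The number $h(\beta)$ is the maximum of $e(\delta)$ over all generic
positions~$\delta$. If $\delta$ is generic for $\beta$, then $t\delta$ is
generic for $t\beta$.
\end{prop}

\begin{proof}
Fix $(F,F')$ in position $\delta$, with stabilizers $P$ and $P'$ in~$G$.
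Abbreviate $R_F=R(F,F)$ and $R_{F'}=R(F',F')$. Then
\[
 Y_\delta=G\times_{P\cap P'}(R_F\cap R_{F'}),\qquad
 X_\beta\cong G\times_{P'}R_{F'}.
\]
Lemma~\ref{l:count}, with $(E,E')=(F,F')$, now gives
$\dim Y_\delta-\dim X_\beta=e(\delta)$.

The varieties $Y_\delta$ partition $X_\beta\times_RX_\beta$. Over a
general point $(M,F)$ of the first factor, the fiber of this product is
$\pi^{-1}(M)$, which has dimension $h(\beta)$. This fiber misses
$Y_\delta$ if $\delta$ is not generic, and otherwise it meets $Y_\delta$
in dimension $e(\delta)$. This proves the first claim.

The position $\delta$ is generic if and only if the action map
$P\times(R_F\cap R_{F'})\to R_F$ is dominant. By generic smoothness and
$P$-equivariance, this holds if and only if some $M\in R_F\cap R_{F'}$
satisfies
\begin{equation}\label{eq:onto}
 \{fM-Mf: f\in\g(F,F)\}+(R_F\cap R_{F'})=R_F .
\end{equation}
Tensor $V$, $F$, and $F'$ with $\CC^t$, and replace $M$ by $M\otimes1$.
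Each of the three spaces in \eqref{eq:onto} is then tensored with
$\End(\CC^t)$, so the equality persists.
\end{proof}

\section{The general kernel}

\begin{thm}\label{t:kernel}
Let $Q$ be any quiver, and let $s,t\geq1$. For all $\xi\in X_{s\beta}$
and $\eta\in X_{t\beta}$,
\begin{equation}\label{eq:kernel}
 \dim\ker d_{\xi,\eta}\geq st\,h(\beta),
\end{equation}
with equality for a general pair. Moreover,
\[
 h(t\beta)=t^2h(\beta)\qquad\text{and}\qquad
 \codim\Omega_{t\beta}=t^2\codim\Omega_\beta .
\]
\end{thm}

\begin{proof}
Choose a generic position $\delta$ with $e(\delta)=h(\beta)$. By
Proposition~\ref{p:second}, a general $\xi=(A,F)$ has an $A$-stable flag
$F'$ in position $s\delta$, and a general $\eta=(B,E)$ has a $B$-stable
flag $E'$ in position $t\delta$. If $f\in\g(F',E')$, then
$fA-Bf\in R(F',E')$. Hence $d_{\xi,\eta}$ maps $U^0$ into $U^1$, in the
notation of Lemma~\ref{l:count}. That lemma gives \eqref{eq:kernel} for a
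general pair, and semicontinuity gives it for every pair.

By Lemma~\ref{l:tangent} there is a point $\xi_0\in X_\beta$ with
$\dim\ker d_{\xi_0,\xi_0}=h(\beta)$. The comparison map of
$\xi_0\otimes\CC^s$ and $\xi_0\otimes\CC^t$ is a direct sum of $st$
copies of $d_{\xi_0,\xi_0}$. So equality in \eqref{eq:kernel} holds for
this pair, and hence for a general pair.

When $s=t$, the pair just constructed lies on the diagonal. The minimum
of $\dim\ker d_{\xi,\xi}$ on $X_{t\beta}$ is therefore $t^2h(\beta)$, and
it equals $h(t\beta)$ by Lemma~\ref{l:tangent}. The statement on
codimensions follows from \eqref{eq:codim}, because
$\chi(t\beta)=t^2\chi(\beta)$.
\end{proof}

\section{Computing the codimension}

No deterministic polynomial time algorithm is known for the rank of an
arbitrary matrix of linear forms in commuting variables. There is one for
noncommuting variables \cite{GGOW,IQS}. Arvind, Chatterjee, and
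Mukhopadhyay extended it to a fixed number of sets of noncommuting
variables, where variables from different sets commute. We need two sets.
Their theorem concerns invertibility over the skew field of \cite{KVV},
which amounts to invertibility under some matrix substitution. We state
it in the latter form.

\begin{thm}[\cite{ACM}]\label{t:ACM}
There is a deterministic polynomial time algorithm for the following
problem. Given square rational matrices $D_1,\dots,D_p$ and
$D'_1,\dots,D'_q$ of the same size, decide whether there exist integers
$s,t\geq1$ and matrices $u_i\in\End(\CC^s)$ and $v_j\in\End(\CC^t)$ such
that
\[
 \sum_iD_i\otimes u_i\otimes1+\sum_jD'_j\otimes1\otimes v_j
\]
is invertible.
\end{thm}

\begin{thm}\label{t:algorithm}
For any quiver, $h(\beta)$ and $\codim\Omega_\beta$ can be computed
deterministically in time polynomial in the size of $Q$, in $m$, and in
$\sum_x\alpha(x)$.
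\end{thm}

\begin{proof}
Let $F$ be a coordinate flag of type $\beta$. In bases of matrix units,
the comparison map of $(A,F)$ and $(B,F)$ is an explicit $n_1\times n_0$
matrix $D$ of polynomial size. Its entries are integer linear forms in
two sets of variables, namely the entries of $A$ and those of~$B$. By
Theorem~\ref{t:kernel}, its generic rank is $\rho=n_0-h(\beta)$.

Substitute matrices $u_i\otimes1$ and $1\otimes v_j$ for the two sets of
variables, as in Theorem~\ref{t:ACM}. We have
$R(F\otimes\CC^s,F\otimes\CC^s)=R(F,F)\otimes\End(\CC^s)$, and likewise
for~$t$. After transposing the $u_i$, the substituted matrix is therefore
the comparison map of a point of $X_{s\beta}$ and a point of
$X_{t\beta}$. By \eqref{eq:kernel}, its rank is at most $st\rho$.

For $0\leq r\leq\min(n_0,n_1)$, border $D$ by $n_1-r$ columns and $n_0-r$
rows of new variables, with zeros in the corner. Put the new variables in
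the first set. The bordered matrix is square, of size $n_0+n_1-r$. If
$r\leq\rho$, then some scalar substitution makes it invertible. If
$r>\rho$, then every matrix substitution has rank at most
\[
 st\,\bigl(\rho+(n_1-r)+(n_0-r)\bigr)<st\,(n_0+n_1-r).
\]
Thus Theorem~\ref{t:ACM} decides whether $r\leq\rho$. Trying every $r$
finds $\rho$, hence $h(\beta)$, and \eqref{eq:codim} gives the
codimension.
\end{proof}

\part{Duality}\label{part:dual}

\section{Parabolic semi-invariants}

Throughout this part $\chi(\beta)=0$. Fix a flag $F^\circ$ of type
$\beta$, with stabilizer $P\subseteq G$, and put
$R_\beta=R(F^\circ,F^\circ)$. The spaces $C^0=C^0(F^\circ,F^\circ)$ and
$C^1=C^1(F^\circ,F^\circ)$ have the same dimension~$n$. Fix bases for
them, and for $A,B\in R_\beta$ define
\[
 \theta(A,B)=\det d_{(A,F^\circ),(B,F^\circ)} .
\]
Let $(p,q)\in P\times P$ act on $C^0$ and $C^1$ by $f\mapsto qfp^{-1}$.
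It then acts on $\det C^1\otimes(\det C^0)^{-1}$ by a character, which we
write as $\sigma(p)\tau(q)$. The comparison map is equivariant, so
\[
 \theta(p\cdot A,q\cdot B)=\sigma(p)\tau(q)\,\theta(A,B).
\]

\begin{defn}
Let $S_\beta$ be the space of polynomials $s$ on $R_\beta$ such that
$s(p\cdot A)=\sigma(p)s(A)$ for all $p\in P$. Define $T_\beta$ in the
same way, using~$\tau$.
\end{defn}

Suppose $N=N(\beta)>0$. Let $R^\circ\subseteq R$ be the dense, open,
$G$-stable set over which $\pi$ is finite and \'etale. For
$M\in R^\circ$, write its filtrations as $g_1F^\circ,\dots,g_NF^\circ$
with $g_k\in G$. We call the points $M_k=g_k^{-1}\cdot M$ of $R_\beta$
\textbf{triangular forms} of~$M$.

\begin{lemma}\label{l:diagonal}
$\theta(M_k,M_l)\neq0$ if and only if $k=l$.
\end{lemma}

\begin{proof}
For $k=l$, use Lemma~\ref{l:tangent}. For $k\neq l$, the map
$f=g_l^{-1}g_k$ satisfies $fM_k=M_lf$ and does not preserve $F^\circ$. It
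therefore gives a nonzero element of the kernel of the comparison map.
\end{proof}

\section{The trace pairing}

\begin{prop}\label{p:trace}
Suppose that $Q$ is acyclic and $N(\beta)>0$. For $s\in S_\beta$ and
$s'\in T_\beta$, the sum
\[
 (s,s')=\sum_{k=1}^N\frac{s(M_k)\,s'(M_k)}{\theta(M_k,M_k)}
\]
depends neither on $M\in R^\circ$ nor on the choice of its triangular
forms.
\end{prop}

\begin{proof}
The rational function $s(A)s'(A)/\theta(A,A)$ on $R_\beta$ is
$P$-invariant. It defines a $G$-invariant rational function $\varphi$ on
$X_\beta=G\times_PR_\beta$. The sum in question is the value at $M$ of
the trace $\Tr\varphi$, a $G$-invariant rational function on~$R$.

Let $\vol$ be a constant nonzero top form on $R$. We claim that
$\varphi\,\pi^*\vol$ is regular on $X_\beta$. Let $U$ be the unipotent
radical of a parabolic subgroup opposite to $P$. The map
$(u,A)\mapsto(u\cdot A,uF^\circ)$ identifies $U\times R_\beta$ with an
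open subset of $X_\beta$. The group $U$ preserves $\vol$. By the proof of
Lemma~\ref{l:tangent}, the form $\pi^*\vol$ is therefore a constant
multiple of $\theta(A,A)\,du\wedge dA$ on this chart, where $du$ is an
invariant top form on~$U$. Hence $\varphi\,\pi^*\vol$ is regular there.
The $G$-translates of the chart cover $X_\beta$, and each element of $G$
multiplies $\vol$ by a constant. This proves the claim.

For a bounded open set $O\subseteq R$, the Cauchy--Schwarz inequality
gives
\[
 \int_O|\Tr\varphi|^2\,|\vol|^2\ \leq\
 N\int_{\pi^{-1}(O)}|\varphi\,\pi^*\vol|^2 .
\]
The right side is finite because $\pi$ is proper. A rational function on
$R$ that is locally square integrable has no poles, so $\Tr\varphi$ is a
$G$-invariant polynomial. Since $Q$ is acyclic, the closure of every
$G$-orbit in $R$ contains $0$, and such a polynomial is constant.
\end{proof}

\begin{cor}\label{c:basis}
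Under the same hypotheses, evaluation at the triangular forms of any
$M\in R^\circ$ gives isomorphisms $S_\beta\to\CC^N$ and
$T_\beta\to\CC^N$.
\end{cor}

\begin{proof}
The functions $\theta(\,\cdot\,,M_l)$ lie in $S_\beta$, so evaluation is
surjective by Lemma~\ref{l:diagonal}. Suppose $s\in S_\beta$ vanishes at
$M_1,\dots,M_N$. Computing the pairing at $M$ shows that $(s,s')=0$ for
every $s'\in T_\beta$.

Now take any $A\in R_\beta\cap R^\circ$. It is one of its own triangular
forms. Computing the pairing at $A$, and using Lemma~\ref{l:diagonal}
there, gives
\[
 s(A)=\bigl(s,\theta(A,\,\cdot\,)\bigr)=0.
\]
The open set $R_\beta\cap R^\circ$ is nonempty because
$G\cdot R_\beta=R$. Hence $s=0$. The argument for $T_\beta$ is the same.
\end{proof}

\section{Vanishing of semi-invariants}

It remains to treat the case $N(\beta)=0$. We use a residue theorem in
which the rank of the bundle may exceed the dimension of the manifold.

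\begin{lemma}\label{l:residue}
Let $Y$ be a compact complex manifold of dimension $h\geq1$. Let $z$ be a
holomorphic section of a vector bundle $E$ on $Y$ with a single zero $y$,
at which the derivative $\iota\colon T_yY\to E_y$ is injective. Suppose
that $\psi\in H^0(Y,K_Y\otimes\bigwedge^hE)$ satisfies $z\wedge\psi=0$,
and that $\psi(y)$ lies in $K_{Y,y}\otimes\bigwedge^h\iota(T_yY)$. Then
$\psi(y)=0$.
\end{lemma}

\begin{proof}
Choose a Hermitian metric on $E$. On $Y\smallsetminus\{y\}$, let $\zeta$
be the smooth section of $E^*$ that takes the value $1$ on $z$ and
vanishes on its orthogonal complement. Contraction defines a form
\[
 \omega=\bigl\<\psi,\ \zeta\wedge(\bar\partial\zeta)^{h-1}\bigr\>
\]
of type $(h,h-1)$, with $d\omega=\pm\<\psi,(\bar\partial\zeta)^h\>$. Away
from $y$, the condition $z\wedge\psi=0$ says that $\psi$ is locally
divisible by~$z$. Also $\<z,\bar\partial\zeta\>=\bar\partial1=0$. Hence
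$d\omega=0$. By Stokes' theorem, $\omega$ has integral zero over every
small sphere around~$y$.

Choose coordinates $w$ centered at $y$ in which $\iota$ is an isometry,
and write
\[
 \psi(y)=c\;dw_1\wedge\dots\wedge dw_h\otimes
 \iota(\partial_1)\wedge\dots\wedge\iota(\partial_h).
\]
We have $z(w)=\iota(w)+O(|w|^2)$. As $\varepsilon\to0$, the pullback of
$\omega$ under $w\mapsto\varepsilon w$ therefore converges, uniformly on
the unit sphere, to
\[
 \pm c\,(h-1)!\;dw_1\wedge\dots\wedge dw_h\wedge
 \sum_j(-1)^{j-1}\frac{\bar w_j}{|w|^{2h}}\bigwedge_{i\neq j}d\bar w_i .
\]
This is $c$ times a nonzero multiple of the Bochner--Martinelli form,
whose integral over the sphere is not zero. Thus $c=0$.
\end{proof}

\begin{prop}\label{p:vanish}
If $\chi(\beta)=0$ and $N(\beta)=0$, then $S_\beta=T_\beta=0$.
\end{prop}

\begin{proof}
Here $h=h(\beta)\geq1$. Let $L$ and $L'$ be the homogeneous line bundles
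on $\Fl_\beta=G/P$ with characters $\sigma$ and~$\tau$. The spaces
$C^k(F,F')$ form vector bundles on $\Fl_\beta\times\Fl_\beta$, and the
definition of $\sigma$ and $\tau$ gives an isomorphism of line bundles
\begin{equation}\label{eq:box}
 \det C^1(F,F')\otimes\det C^0(F,F')^{-1}\cong L_F\otimes L'_{F'} .
\end{equation}

Suppose $s\in S_\beta$ is nonzero. The rule
$(M,gF^\circ)\mapsto s(g^{-1}\cdot M)$ defines a nonzero section of the
pullback of $L$ to $X_\beta$. By generic smoothness we can choose a
smooth point $M$ of $\Omega_\beta$, over which
$X_\beta\to\Omega_\beta$ is smooth, together with a point $y$ of
$Y=\pi^{-1}(M)$ at which $s(y)\neq0$. View $Y$ as a submanifold of
$\Fl_\beta$ of dimension~$h$. Lemma~\ref{l:tangent} gives an exact
sequence of bundles on $Y$, with fibers
\[
 0\longrightarrow T_FY\longrightarrow C^0(F,F)\longrightarrow C^1(F,F)
 \longrightarrow R/T_M\Omega_\beta\longrightarrow0 .
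\]
The last term is constant, of dimension~$h$. Taking determinants and
using \eqref{eq:box} shows that $K_Y\cong(L\otimes L')|_Y$.

Now hold the first flag fixed at $y$. For $k=0,1$, let $E^k$ be the
bundle on $Y$ with fiber $C^k(y,F)$, and let $d\colon E^0\to E^1$ be the
comparison map of $(M,y)$ and $(M,F)$. The identity of $V$ defines a
section $z$ of $E^0$ with $d(z)=0$. This section vanishes only at $F=y$.
Up to sign, its derivative there is the inclusion of $T_yY$ in
$C^0(y,y)$.

Choose $r_1,\dots,r_h\in R$ that give a basis of $R/T_M\Omega_\beta$.
They define global sections of~$E^1$. Consider the bundle map
\[
 \textstyle\bigwedge^{n-h}E^0\longrightarrow\det E^1,\qquad
 f_1\wedge\dots\wedge f_{n-h}\longmapsto
 d(f_1)\wedge\dots\wedge d(f_{n-h})\wedge r_1\wedge\dots\wedge r_h .
\]
By \eqref{eq:box}, it is a section $\kappa$ of
$L'\otimes\bigwedge^hE^0$. It kills every product that has $z$ as a
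factor, which means that $z\wedge\kappa=0$. At the point $y$, the kernel
of $d$ is $T_yY$, and the $r_i$ give a basis of its cokernel. So
$\kappa(y)$ is a nonzero element of $L'_y\otimes\bigwedge^hT_yY$.

The product $\psi=s\kappa$ is thus a section of
$K_Y\otimes\bigwedge^hE^0$ that satisfies the hypotheses of
Lemma~\ref{l:residue} and does not vanish at~$y$. This contradiction
shows that $S_\beta=0$. For $T_\beta$, hold the second flag fixed
instead.
\end{proof}

\begin{thm}\label{t:duality}
Let $Q$ be acyclic, and let $\chi(\beta)=0$. Then
$\dim S_\beta=\dim T_\beta=N(\beta)$. If $M_1,\dots,M_N$ are triangular
forms of a general representation, then the functions
$\theta(\,\cdot\,,M_k)$ and $\theta(M_k,\,\cdot\,)$ are bases of
$S_\beta$ and $T_\beta$, and
\begin{equation}\label{eq:reproduce}
 \theta(A,B)=\sum_{k=1}^N
 \frac{\theta(A,M_k)\,\theta(M_k,B)}{\theta(M_k,M_k)} .
\end{equation}
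\end{thm}

\begin{proof}
If $N=0$, then both spaces vanish by Proposition~\ref{p:vanish}, and so
does~$\theta$. If $N>0$, then the claims about dimensions and bases
follow from Corollary~\ref{c:basis} and Lemma~\ref{l:diagonal}. For fixed
$B$, the two sides of \eqref{eq:reproduce} lie in $S_\beta$ and agree at
$A=M_1,\dots,M_N$. They are equal by Corollary~\ref{c:basis}.
\end{proof}

\begin{remark}
For a quiver with oriented cycles, the span of the functions
$\theta(\,\cdot\,,B)$ still has dimension $N(\beta)$. To see this,
replace each vertex $x$ by a new arrow $x'\to x''$, let each old arrow
run from $(ta)'$ to $(ha)''$, and copy the dimensions at $x$ to both $x'$
and~$x''$. The new quiver is acyclic. The new arrows are generically
invertible, so the number of filtrations is unchanged. The block
triangular representations in which they are identity maps have dense
$P$-saturation, and on these the new determinant restricts to
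$\pm\theta$.
\end{remark}

\part{Quiver coefficients}\label{part:coeff}

\section{Schubert conditions as legs}

Let $\beta$ be any type. For each vertex $x$, choose a word $\omega_x$ of
length $\alpha(x)$ in which the letter $i$ occurs $\beta_i(x)$ times.
Given a complete flag $E_\bullet$ in $V_x$, the word defines the Schubert
cell of flags $F$ in $V_x$ such that, for all $i$ and~$p$,
\[
 \dim(F_i\cap E_p)=\#\{q\leq p:\omega_x(q)\leq i\}.
\]
Write $[\omega_x]$ for the class of its closure. If the codimensions of
these cells add up to $\chi(\beta)$, put
\[
 N(\beta,\omega)=\int_{\Fl_\beta}\ctop(\EE_\beta)\prod_x[\omega_x].
\]
These are the Schubert numbers of the variety of filtrations of a general
representation.

Attach to each vertex $x$ a \textbf{leg}
$x_1\to x_2\to\dots\to x_{\alpha(x)}=x$. Extend $\beta$ to a type
$\beta^\omega$ on the enlarged quiver by setting
\[
 \beta^\omega_i(x_p)=\#\{q\leq p:\omega_x(q)=i\}.
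\]
Let $t*\omega$ be obtained from $\omega$ by repeating every letter $t$
times.

\begin{prop}\label{p:legs}
We have $\chi(\beta^\omega)=0$, and $N(t\beta,t*\omega)=N(t\beta^\omega)$
for all $t\geq1$. In particular, if $Q$ is acyclic, then
$N(\beta,\omega)=\dim S_{\beta^\omega}$.
\end{prop}

\begin{proof}
The top Chern class for $t\beta^\omega$ is the product of
$\ctop(\EE_{t\beta})$ with one factor for each leg. By \eqref{eq:N} and
the projection formula, it suffices to show that the factor for the leg
at $x$ pushes forward to $[t*\omega_x]$ when the flags at the new
vertices are forgotten. Comparing degrees then also gives
$\chi(\beta^\omega)=0$.

Regard that leg as a quiver in its own right, with dimension $tp$
at~$x_p$. Its representation
$E_t\subset E_{2t}\subset\dots\subset E_{t\alpha(x)}$ has a dense orbit
and a connected stabilizer. Let $Y$ be the variety of filtrations of this
representation that have the given type. It has an open subset on which
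each $F_i(x_p)$ is the whole of $F_i(x)\cap E_{tp}$. This subset maps
isomorphically onto the Schubert cell of $t*\omega_x$. In particular $Y$
is nonempty.

Since the orbit is dense, $Y$ is a general fiber, and its class is the
factor in question. The preimage of the orbit is irreducible and the
stabilizer is connected, so $Y$ is irreducible. It therefore maps
birationally onto the Schubert variety, as required. The last claim
follows from Theorem~\ref{t:duality}.
\end{proof}

\section{Quiver coefficients count filtrations}

Let $Q$ be acyclic, and let $\gamma=(\gamma_1,\dots,\gamma_m)$ be a type
with total dimension vector~$v$. The \textbf{quiver polynomial} of
$\gamma$ is the equivariant pushforward $\QQ_\gamma=\pi_*[X_\gamma]$. It
is a polynomial of degree $-\chi(\gamma)$ in the Chern classes of the
universal bundles $\VV_x$, and it equals $[\Omega_\gamma]$ when $\pi$ is
birational onto its image. Equivalently, $\QQ_\gamma$ is the pushforward
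of $\ctop(\EE_\gamma)$ from the bundle of flags of type $\gamma$ in~$\VV$.

Put $\MM_x=\bigoplus_{ha=x}\VV_{ta}$, and evaluate supersymmetric Schur
functions on Chern roots. Since $Q$ is acyclic, there is a unique
expansion
\begin{equation}\label{eq:buch}
 \QQ_\gamma=\sum_\mu c_\mu(\gamma)\prod_x s_{\mu_x}(\VV_x-\MM_x)
\end{equation}
in which $\mu_x$ has at most $v(x)$ rows \cite{Buch}. Fix such a list
$\mu$, with total size $|\mu|=-\chi(\gamma)$.

Let $W_x$ be a vector space of dimension $v(x)+|\mu|$. Define a
projective representation $\Pi$ recursively by
\[
 \Pi_x=W_x\oplus\bigoplus_{ha=x}\Pi_{ta},
\]
with the arrows acting by inclusion. Put $\gamma_0=\dim\Pi-v$, and let
$\hat\gamma=(\gamma_0,\gamma_1,\dots,\gamma_m)$. Set
\[
 k_x=|\mu|+\sum_{ha=x}v(ta),\qquad\text{so that}\qquad
 \gamma_0(x)=k_x+\sum_{ha=x}\gamma_0(ta)\geq k_x .
\]
Let $\nu_x$ be the complement of $\mu_x$ in the rectangle with $v(x)$
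rows and $k_x$ columns. Finally, let $\omega_x$ be the word in the
letters $0,\dots,m$, with content $\hat\gamma(x)$, determined by two
rules:
\begin{itemize}
\item the nonzero letters weakly decrease from left to right; and
\item the $j$th nonzero letter from the right has exactly $(\nu_x)_j$
zeros to its left.
\end{itemize}
Then $[\omega_x]$ is the Grassmannian Schubert class $s_{\nu_x}(\VV_x)$,
where $\VV_x$ now denotes the quotient of $\Pi_x$ by the step of
dimension $\gamma_0(x)$. In the same way,
$[t*\omega_x]=s_{t*\nu_x}(\VV_x)$ for the type $t\hat\gamma$.

\begin{prop}\label{p:coeff}
$c_{t*\mu}(t\gamma)=N(t\hat\gamma,t*\omega)$ for every $t\geq1$.
\end{prop}

\begin{proof}
We first take $t=1$. Let $Z$ be the scheme of quotient representations of
$\Pi$ of dimension~$v$. Order the vertices so that every arrow points
forward. Once the quotients at earlier vertices are chosen, $\VV_x$ is an
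arbitrary quotient of $W_x\oplus\MM_x$ of rank $v(x)$. Its kernel $\KK_x$
has rank~$k_x$. So $Z$ is a tower of Grassmann bundles, of dimension
\[
 \sum_xv(x)k_x=\<\gamma_0,v\>.
\]
This is the expected dimension. Hence the class of $Z$ in the product of
the Grassmannians of the $\Pi_x$ is $\ctop(\EE_{(\gamma_0,v)})$.

The bundle $\EE_{\hat\gamma}$ is an extension of $\EE_{(\gamma_0,v)}$ by
the bundle $\EE_\gamma$ formed from the flags in~$\VV$. Integrating over
those flags first, we find
\begin{equation}\label{eq:Z}
 N(\hat\gamma,\omega)=\int_Z\QQ_\gamma(\VV)\prod_xs_{\nu_x}(\VV_x).
\end{equation}

Let $\rho$ be the Grassmann bundle in the tower that belongs to~$x$. For
a partition $\lambda$ with at most $v(x)$ rows,
\[
 s_\lambda(\VV_x-\MM_x)=s_\lambda(-\KK_x)=s_{\lambda'}(\KK_x^*).
\]
This class is zero unless $\lambda$ fits in the $v(x)\times k_x$
rectangle, and those that fit form a basis over the cohomology of the
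base of~$\rho$. The relative diagonal of $\rho$ has class
\[
 \ctop(\KK_x^*\boxtimes\VV_x)=
 \sum_\lambda s_{\lambda'}(\KK_x^*)\otimes s_{\lambda^\vee}(\VV_x)
\]
by the dual Cauchy identity, where $\lambda^\vee$ is the complement of
$\lambda$ in the rectangle. The diagonal acts as the identity, so
\[
 \rho_*\bigl(s_\lambda(\VV_x-\MM_x)\,s_{\nu_x}(\VV_x)\bigr)=
 \begin{cases}1&\text{if }\lambda=\mu_x,\\0&\text{otherwise.}\end{cases}
\]
Substitute \eqref{eq:buch} in \eqref{eq:Z}, and push forward from the
last vertex to the first. Only $c_\mu(\gamma)$ survives.

For general $t$, repeat the argument with $W_x\otimes\CC^t$ in place
of~$W_x$. The rectangle becomes $tv(x)\times tk_x$, and the complement of
$t*\mu_x$ in it is $t*\nu_x$.
\end{proof}

\begin{thm}\label{t:coeff}
Let $Q$ be acyclic, let $|\mu|=-\chi(\gamma)$, and put
$\beta=\hat\gamma^{\,\omega}$.
\begin{enumerate}
\item $c_\mu(\gamma)=N(\beta)=\dim S_\beta$.
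\item For each $t\geq1$, we have $c_{t*\mu}(t\gamma)\neq0$ if and only if
$c_\mu(\gamma)\neq0$.
\item Whether $c_\mu(\gamma)=0$ can be decided deterministically, in time
polynomial in $m$, in $\sum_xv(x)$, and in the number of paths in~$Q$.
\end{enumerate}
\end{thm}

\begin{proof}
Propositions~\ref{p:coeff} and~\ref{p:legs} give
$c_{t*\mu}(t\gamma)=N(t\beta)$ for all $t$. The quiver with legs is
acyclic, so the first claim follows from Theorem~\ref{t:duality}. The
number $N(t\beta)$ is nonzero exactly when $h(t\beta)=0$, so the second
follows from Theorem~\ref{t:kernel}.

The space $\Pi_x$ has one summand $W_y$ for each path from a vertex $y$
to~$x$, including the path of length zero. The quiver with legs and the
total dimension of $\beta$ therefore have polynomial size, and the third
claim follows from Theorem~\ref{t:algorithm}.
\end{proof}

\section{Dynkin quivers}

Every orbit closure of a Dynkin quiver is a filtration locus. The
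following lemma is a variant of Reineke's desingularization
\cite{Reineke}. Since the Auslander--Reiten quiver has no oriented
cycles, the indecomposables can be listed as $I_1,\dots,I_m$ so that
\[
 \Hom(I_k,I_l)=0\ \text{ for }k<l,\qquad
 \Ext^1(I_l,I_k)=0\ \text{ for }k\leq l .
\]
For $M=\bigoplus_kI_k^{\oplus n_k}$, let $\gamma(M)$ be the type with
$\gamma_k=n_k\dim I_k$.

\begin{lemma}\label{l:reineke}
The map $\pi$ for the type $\gamma(M)$ is birational onto
$\overline{\mathcal O}_M$.
\end{lemma}

\begin{proof}
The representation $I_k^{\oplus n_k}$ has no self-extensions, so its
orbit is open. On a dense open subset of $X_{\gamma(M)}$, the $k$th
subquotient is therefore isomorphic to $I_k^{\oplus n_k}$ for every~$k$.
Such a filtration splits, by the condition on $\Ext^1$. Hence this open
set maps onto $\mathcal O_M$.

By the condition on $\Hom$, the representation $M$ has only one
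subrepresentation isomorphic to $I_1^{\oplus n_1}$. The same argument
applies to the quotient, and so on. Thus $\pi$ is injective on the open
set, and it is birational onto its image.
\end{proof}

\begin{cor}\label{c:dynkin}
Let $M$ be a representation of a Dynkin quiver with any orientation, and
let $|\mu|=\codim\overline{\mathcal O}_M$. Then $c_\mu(M)=\dim S_\beta$,
where $\beta$ is the type built above from $\gamma(M)$ and~$\mu$. For
each $t\geq1$,
\[
 c_{t*\mu}(M^{\oplus t})\neq0\quad\Longleftrightarrow\quad c_\mu(M)\neq0 .
\]
Given $\mu$ and the multiplicities $n_k$, this condition can be decided
deterministically, in time polynomial in $\dim M$ and the size of~$Q$.
\end{cor}

\begin{proof}
By Lemma~\ref{l:reineke}, we have $c_\mu(M)=c_\mu(\gamma(M))$. Also
$\gamma(M^{\oplus t})=t\gamma(M)$. The numbers of paths and of positive
roots of a Dynkin quiver are at most quadratic in its number of vertices,
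and knitting the Auslander--Reiten quiver orders the roots in polynomial
time. Now apply Theorem~\ref{t:coeff}.
\end{proof}

\begin{thebibliography}{GGOW20}

\bibitem[ACM24]{ACM}
V.~Arvind, A.~Chatterjee, and P.~Mukhopadhyay, \emph{Trading determinism
for noncommutativity in Edmonds' problem}, Proc.\ 65th IEEE Symposium on
Foundations of Computer Science, 2024.

\bibitem[Bel04]{Belkale}
P.~Belkale, \emph{Invariant theory of $GL(n)$ and intersection theory of
Grassmannians}, Int. Math. Res. Not. (2004), no.~69, 3709--3721.

\bibitem[Buc08]{Buch}
A.~S. Buch, \emph{Quiver coefficients of Dynkin type}, Michigan Math. J.
\textbf{57} (2008), 93--120.

\bibitem[BF99]{BF}
A.~S. Buch and W.~Fulton, \emph{Chern class formulas for quiver
varieties}, Invent. Math. \textbf{135} (1999), 665--687.

\bibitem[DSW07]{DSW}
H.~Derksen, A.~Schofield, and J.~Weyman, \emph{On the number of
subrepresentations of a general quiver representation}, J. London Math.
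Soc. (2) \textbf{76} (2007), 135--147.

\bibitem[DW00]{DW}
H.~Derksen and J.~Weyman, \emph{Semi-invariants of quivers and saturation
for Littlewood--Richardson coefficients}, J. Amer. Math. Soc. \textbf{13}
(2000), 467--479.

\bibitem[Fei26]{Fei}
J.~Fei, \emph{Flag varieties of general quiver representations:
characteristic classes and semi-invariants}, \textsf{arXiv:2607.12458}.

\bibitem[GGOW20]{GGOW}
A.~Garg, L.~Gurvits, R.~Oliveira, and A.~Wigderson, \emph{Operator
scaling: theory and applications}, Found. Comput. Math. \textbf{20}
(2020), 223--290.

\bibitem[Gri76]{Griffiths}
P.~Griffiths, \emph{Variations on a theorem of Abel}, Invent. Math.
\textbf{35} (1976), 321--390.

\bibitem[GH78]{GH}
P.~Griffiths and J.~Harris, \emph{Residues and zero-cycles on algebraic
varieties}, Ann. of Math. (2) \textbf{108} (1978), 461--505.

\bibitem[IQS18]{IQS}
G.~Ivanyos, Y.~Qiao, and K.~V. Subrahmanyam, \emph{Constructive
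non-commutative rank computation is in deterministic polynomial time},
Comput. Complexity \textbf{27} (2018), 561--593.

\bibitem[KVV20]{KVV}
I.~Klep, V.~Vinnikov, and J.~Vol\v{c}i\v{c}, \emph{Multipartite rational
functions}, Doc. Math. \textbf{25} (2020), 1285--1313.

\bibitem[KMS06]{KMS}
A.~Knutson, E.~Miller, and M.~Shimozono, \emph{Four positive formulae for
type~$A$ quiver polynomials}, Invent. Math. \textbf{166} (2006),
229--325; \textsf{arXiv:math/0308142}.

\bibitem[KT99]{KT}
A.~Knutson and T.~Tao, \emph{The honeycomb model of $GL_n(\CC)$ tensor
products I: proof of the saturation conjecture}, J. Amer. Math. Soc.
\textbf{12} (1999), 1055--1090.

\bibitem[PR25]{PR}
I.~Pak and C.~Robichaux, \emph{Vanishing of Schubert coefficients in
probabilistic polynomial time}, preprint, 2025.

\bibitem[PSP08]{PSP}
P.~Pragacz, V.~Srinivas, and V.~Pati, \emph{Diagonal subschemes and
vector bundles}, Pure Appl. Math. Q. \textbf{4} (2008), 1233--1278.

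\bibitem[Rei03]{Reineke}
M.~Reineke, \emph{Quivers, desingularizations and canonical bases},
Studies in memory of Issai Schur, Progr. Math., vol.~210, Birkh\"auser,
2003, pp.~325--344.

\bibitem[Sch92]{Schofield}
A.~Schofield, \emph{General representations of quivers}, Proc. London
Math. Soc. (3) \textbf{65} (1992), 46--64.

\bibitem[Wat15]{Watanabe}
M.~Watanabe, \emph{Tensor product of Kra\'skiewicz and Pragacz modules},
J. Algebra \textbf{443} (2015), 422--429.

\bibitem[W3F26]{Three}
\emph{The weight of three flags}, preprint, \textsf{arXiv:2612.45309}.

\end{thebibliography}

\end{document}
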